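\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{introA}{Theorem \ref{thm:remainder}}
\newtheorem*{introB}{Theorem \ref{thm:sharp}}
\newtheorem*{introC}{Theorem \ref{thm:resonant}}
\newtheorem*{introD}{Theorem \ref{thm:three}}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\O{\mathcal{O}}

\begin{document}

\title[Degree Growth on Affine Varieties]
{Degree Growth of Endomorphisms of Affine Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a dominant endomorphism of a complex affine variety, with dynamical
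degrees $\lambda_1,\lambda_2$. When $\lambda_2<\lambda_1^2$, we find the optimal
size of the remainder in the asymptotic formula for $\deg(f^n)$. Its exponential
rate is $\lambda_2/\lambda_1$, whereas the best rate for general rational maps is
$\sqrt{\lambda_2}$. When $\lambda_2=\lambda_1^2$, we lower the known bound on the
polynomial factor in the degree growth. In dimension at most three this gives the
upper bound in Silverman's conjecture.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the degrees of the iterates of a polynomial map of $\C^N$, and
more generally of a dominant endomorphism $f$ of an affine variety $X$ of dimension
$N\ge2$. These degrees grow at the exponential rate $\lambda_1$, the first dynamical
degree. We consider two finer questions: the size of the second term, and the size
of the polynomial factor. Our main tool is the support function of a Newton polygon.

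The answer depends on the second dynamical degree, which satisfies
$\lambda_2\le\lambda_1^2$. Suppose first that the inequality is strict. For any
dominant rational map, the first degree then satisfies
\begin{equation}\label{eq:known}
\deg_1(f^n)=C\lambda_1^n+O(\eta^n)\qquad\text{for every }\eta>\sqrt{\lambda_2}.
\end{equation}
This is due to Boucksom, Favre and Jonsson \cite{BFJ} for surfaces, and to Dang and
Favre \cite{DF} in all dimensions. Hu \cite{Hu} extended it to all codimensions, and
showed that $\sqrt{\lambda_2}$ cannot be lowered for rational maps. On affine
varieties, the spectral gap behind \eqref{eq:known} has been combined with
valuations at infinity to prove that $\lambda_1$ is algebraic \cite{DF,AX}. On
$\C^2$, Favre and Jonsson \cite{FJ} showed that the degrees satisfy a linear
recurrence. These results leave open the true size of the remainder for polynomial
maps in higher dimension. We determine it.

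Fix an embedding $X\subset\C^M$. We write $\deg(f^n)$ for the largest normalized
order of pole of $f^n$ at infinity (\S\ref{subsec:val}). On $\C^N$ it is the usual
degree.

\begin{introA}
Assume $\lambda_2<\lambda_1^2$. Then there is a periodic sequence $C_n\ge1$ such that
\[
\deg(f^n)=C_n\lambda_1^n+O\bigl(\deg_2(f^n)/\lambda_1^n\bigr).
\]
In particular, the remainder is $O(\eta^n)$ for every $\eta>\lambda_2/\lambda_1$.
For $X=\C^N$ the sequence $C_n$ is constant.
\end{introA}

The relative error in \eqref{eq:known} is thus replaced by its square. One
consequence is that $\lambda_1$ is a Pisot number for every polynomial map with
$\lambda_2<\lambda_1$ (Corollary~\ref{cor:pisot}). No further improvement of the
rate is possible.

\begin{introB}
For every $N\ge3$ there is a dominant polynomial map of $\C^N$ with
$\lambda_2<\lambda_1^2$ such that the circle $|t|=\lambda_1/\lambda_2$ is a natural
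boundary for $\sum_n\deg(f^n)t^n$.
\end{introB}

Next, we turn to the resonant case $\lambda_2=\lambda_1^2$. Let
\[
\ell_f=\inf\{\ell\ge0 \mid \deg(f^n)=O(n^\ell\lambda_1^n)\},
\]
and let $r$ be the largest integer with $\lambda_r=\lambda_1^r$. Silverman
\cite[Conjecture 2]{Si} conjectured, for rational maps of $\P^N$, that $\ell_f$ is an
integer and that $\ell_f\le N$. Both assertions hold for monomial maps by a theorem
of Lin \cite{L1}. Hu \cite[Theorem 1.1]{Hu} proved that $\ell_f\le 2(r-1)$ for all
rational maps. The inequality $\ell_f\le N$ fails in that generality: there is a
birational map of $\P^3$ with $\ell_f=4$ \cite[Example 1.11]{Ur}. On affine varieties
Hu's bound is never attained when $r\ge 2$.

\begin{introC}
Assume $r\ge2$. Then
\[
\deg(f^n)=O\bigl(n^{2(r-1)^2/r}\,\lambda_1^n\bigr).
\]
In particular $\ell_f\le1$ if $r=2$, and $\ell_f<N$ if $N\le3$.
\end{introC}

The bound for $r=2$ is sharp. This theorem falls short of Silverman's conjecture for
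affine varieties. We do not prove that $\ell_f$ is an integer, and for $N\ge4$ we get
$\ell_f\le N$ only when $2(r-1)^2/r\le N$.

Both improvements come from one estimate for ratios of valuations
(Proposition~\ref{prop:ratio}). In terms of degrees alone, it yields the following
inequality. Here $s$ is the number of divisors at infinity.

\begin{introD}
There is a constant $C$ such that, for every $n\ge s$, some $L\in\{1,\dots,s\}$ satisfies
\[
\deg(f^{n-L})\deg(f^{n+L})\ \ge\ \deg(f^n)^2-C\deg_2(f^n).
\]
For $X=\C^N$ we have
$\bigl|\deg(f^{n-1})\deg(f^{n+1})-\deg(f^n)^2\bigr|\le C\deg_2(f^n)$.
\end{introD}

The closest earlier result is Hu's inequality, recalled in
Theorem~\ref{thm:cited}(2). It applies to all rational maps, and bounds the same
determinant by $C\deg_1(f^n)\sqrt{\deg_2(f^n)}$. The passage from such inequalities to
polynomial bounds in \S\ref{subsec:res} follows Hu's method. The use of valuations at
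infinity in this subject goes back to Favre and Jonsson; see \cite{FJ}.

\section{Degrees on affine varieties}

Throughout, $X\subset\C^M$ is an irreducible closed subvariety of dimension $N\ge2$,
with coordinate functions $x_1,\dots,x_M$, and $f:X\to X$ is a dominant morphism.
When we write $X=\C^N$, we mean the identity embedding. The letter $C$ denotes
positive constants which may depend on $X$ and $f$, but not on $n$.

\subsection{Valuations at infinity}\label{subsec:val}

Let $\overline X$ be the normalization of the closure of $X$ in $\P^M$. Let $H$ be
the pull back of the hyperplane at infinity. It is an ample effective Cartier
divisor on $\overline X$, with prime components $E_1,\dots,E_s$.

By a valuation we mean a real valuation of $\C(X)$ which is trivial on $\C$. For a
valuation $v$, set
\[
\varphi_n(v)=\max\{0,-v(x_1\circ f^n),\dots,-v(x_M\circ f^n)\}.
\]
Then $\varphi_0(v)$ is the value of $v$ on a local equation of $H$. Put
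$w_i=\ord_{E_i}/\ord_{E_i}(H)$. For a nonzero $P\in\O(X)$, and for the iterates of
$f$, define
\[
\deg P=\max_i\,(-w_i(P)),\qquad d_n=\deg(f^n)=\max_i\varphi_n(w_i).
\]

\begin{ex}
For $X=\C^N$ we have $s=1$, and these are the usual degrees of a polynomial and of a
polynomial map.
\end{ex}

\begin{ex}\label{ex:period}
Embed $X=\C^*\times\C$ in $\C^4$ by $(x,x^2,x^{-1},y)$. Then $\overline X$ is the
toric surface of the triangle with vertices $(2,0)$, $(-1,0)$, $(0,1)$. We have
$s=2$ and $\deg(x^iy^j)=\max\{i/2,-i\}+j$. For $f(x,y)=(x^{-2},y)$ we get $d_n=2^n$
for $n$ even, and $d_n=2^{n+1}$ for $n$ odd.
\end{ex}

Since $\overline X$ is normal, the $\Q$-Cartier divisor
\begin{equation}\label{eq:effective}
\Div(P)+(\deg P)\,H
\end{equation}
is effective. Hence $-v(P)\le\deg P\cdot\varphi_0(v)$ for every valuation $v$.
Applying this to the valuation $F\mapsto v(F\circ f^n)$ and the functions
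$x_j\circ f^m$, we obtain
\begin{equation}\label{eq:submult}
\varphi_{n+m}(v)\le d_m\,\varphi_n(v).
\end{equation}
In particular, $d_{n+m}\le d_nd_m$.

An \emph{affine form} is a linear combination $Q$ of $1,x_1,\dots,x_M$. For given $v$
and $n$, we have $-v(Q\circ f^n)\le\varphi_n(v)$, with equality for all $Q$ outside a
proper linear subspace.

\subsection{Dynamical degrees}

For $0\le k\le N$, let $\deg_k(f^n)$ be the intersection number
$((f^n)^*H)^k\cdot H^{N-k}$, computed on a resolution of the rational map
$f^n:\overline X\dashrightarrow\overline X$. We abbreviate $e_n=\deg_2(f^n)$. One has
\begin{equation}\label{eq:degk}
\deg_k(f^{n+m})\le C\deg_k(f^n)\deg_k(f^m),\qquad \deg_k(f^n)\le C\deg_k(f^{n+1}).
\end{equation}
For the first inequality see \cite{DS,Da}. For the second, note that $f^*H$ is big.
So $Kf^*H-H$ is linearly equivalent to an effective divisor for some $K$. Pull this
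back by $f^n$ and intersect with nef divisors.

The dynamical degrees $\lambda_k=\lim_n\deg_k(f^n)^{1/n}$ form a log-concave
sequence \cite{Da}. For a general affine form $Q$, the polar divisor of $Q\circ f^n$
on $\overline X$ is $\sum_i\varphi_n(\ord_{E_i})E_i$. Therefore
\[
\deg_1(f^n)=\sum_i\varphi_n(\ord_{E_i})\,(E_i\cdot H^{N-1}),
\]
and $C^{-1}d_n\le\deg_1(f^n)\le Cd_n$. It follows that $\lambda_1=\lim d_n^{1/n}$,
and that $d_n\ge\lambda_1^n$ by submultiplicativity.

We will use the following results. They hold for all dominant rational self-maps of
normal projective varieties.

\begin{thm}\label{thm:cited}
Let $1\le k\le N-1$.
\begin{enumerate}
\item {\rm(\cite[Theorem 1]{DF} for $k=1$; \cite[Theorem 1.5]{Hu}.)} If
$\lambda_k^2>\lambda_{k-1}\lambda_{k+1}$, then $\deg_k(f^n)/\lambda_k^n$ has a finite
positive limit.
\item {\rm(\cite[Theorem 1.8]{Hu}.)} For all $n\ge1$,
\[
\left|\log\frac{\deg_k(f^{n-1})\deg_k(f^{n+1})}{\deg_k(f^n)^2}\right|
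\le C\,\frac{\sqrt{\deg_{k-1}(f^n)\deg_{k+1}(f^n)}}{\deg_k(f^n)}.
\]
\end{enumerate}
\end{thm}

\section{Support functions on the dual graph}

In this section we fix a smooth projective variety $Y$ with a birational morphism to
$\overline X$. We assume that the pull back of $H$, still denoted by $H$, has simple
normal crossing support. We also fix a very ample divisor $A$ on $Y$. Constants may
depend on $Y$.

\subsection{Monomial valuations}\label{subsec:monomial}

The \emph{dual graph} $\Gamma$ has a vertex for each component $E$ of $H$ on $Y$. It
has an edge for each irreducible component $Z$ of an intersection $E\cap E'$ with
$E\ne E'$.

Let $t,u$ be local equations of $E,E'$ at the generic point of $Z$. A nonzero
$F\in\O(X)$ is a finite sum of distinct Laurent monomials $t^{-i}u^{-j}$ multiplied by
units of $\O_{Y,Z}$. The monomial valuation $v$ with weights $\alpha,\beta\ge0$ is
given by
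\[
-v(F)=\max\{i\alpha+j\beta\},
\]
where the maximum is over the monomials in the sum. In other words, $-v(F)$ is the
support function of the Newton polygon of $F$ along $Z$. With $a=\ord_E(H)$ and
$b=\ord_{E'}(H)$, we identify the edge with the segment of valuations
\[
v_\theta,\quad 0\le\theta\le1,\qquad\text{with weights }\bigl((1-\theta)/a,\ \theta/b\bigr).
\]
Thus $\Gamma$ is a set of valuations on which $\varphi_0=1$, and $w_1,\dots,w_s$ are
among its vertices. On each edge, the functions $v\mapsto-v(F)$ and $\varphi_n$ are
convex and piecewise affine, with rational break points. By a \emph{path} we mean an
edge path in $\Gamma$ without repeated vertices, possibly reduced to one vertex.
There are finitely many paths.

We will compute on surfaces. Let $S\subset Y$ be cut out by $N-2$ general members of
base point free linear systems; for $N=2$ take $S=Y$. By Bertini's theorem, $S$ is
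smooth and meets the strata of $H$ transversally. So the dual graph of $H|_S$ maps to
$\Gamma$. Suppose that finitely many functions $F$ are given in advance. Then $S$
avoids the proper closed subsets of each $Z$ where one of the above units fails to be
a unit. Likewise, the orders of the $F$ along $E$ equal their orders along each
component of $E\cap S$. So restriction to $S$ does not change their support functions.

\subsection{Ratios of support functions}

The first lemma is the classical fact that a ramification index is at most the degree
of the field extension.

\begin{lem}\label{lem:index}
Let $t,u$ be local coordinates at a smooth point of an irreducible surface $S$. Let
$v$ be the monomial valuation with positive weights $\alpha,\beta$, where
$\alpha/\beta\notin\Q$. Suppose that $F,G\in\C(S)^*$ satisfy
\[
-v(F)=i\alpha+j\beta,\qquad -v(G)=k\alpha+l\beta,\qquad il-jk\ne0.
\]
Then $F,G$ are algebraically independent, and $|il-jk|\le[\C(S):\C(F,G)]$.
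\end{lem}

\begin{proof}
The value group of $v$ is $\Z\alpha\oplus\Z\beta$. The subgroup $\Lambda$ generated by
$v(F)$ and $v(G)$ has index $|il-jk|$. Distinct monomials in $F,G$ have distinct
values. So a nonzero polynomial in $F,G$ is a nonzero function, with value in
$\Lambda$. Choose monomials in $t,u$ whose values represent the cosets of $\Lambda$.
In a linear relation among them over $\C[F,G]$, the nonzero terms would have distinct
values. Hence they are linearly independent over $\C(F,G)$.
\end{proof}

\begin{prop}\label{prop:ratio}
Let $v,v'$ be the ends of a path on which $\varphi_n\ge c>0$. Then for every nonzero
$P\in\O(X)$,
\[
\left|\frac{v(P\circ f^n)}{\varphi_n(v)}-\frac{v'(P\circ f^n)}{\varphi_n(v')}\right|
\le C\deg P\cdot\frac{e_n}{c^2},
\]
where $C$ does not depend on $P$, $c$ or $n$.
\end{prop}

\begin{proof}
Choose an affine form $Q$ such that $G=Q\circ f^n$ satisfies $-w(G)=\varphi_n(w)$ at
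one interior point $w$ of each interval of $\Gamma$ on which $\varphi_n$ is affine.
The function $w\mapsto-w(G)$ is convex and at most $\varphi_n$. So it equals
$\varphi_n$ on every edge. Put $F=P\circ f^n$. Let $S$ be the intersection of $N-2$
general members of $|A|$. It is irreducible and meets every $Z$.

First we bound the degree of the map $(F,G):S\dashrightarrow\P^1\times\P^1$. Blow up
$S$ so that $F$, $G$ and $f^n:S\dashrightarrow\overline X$ become morphisms. The polar
divisors $D_F,D_G$ and the divisor $B=(f^n)^*H$ are then nef. Pulling back
\eqref{eq:effective} gives $D_F\le(\deg P)B$ and $D_G\le B$. So the degree is
\[
D_F\cdot D_G\le\deg P\cdot B^2=\deg P\cdot\bigl(((f^n)^*H)^2\cdot A^{N-2}\bigr)
\le C\deg P\cdot e_n .
\]
The last step holds because $H$ is nef and big on $Y$, so that $KH-A$ is linearly
equivalent to an effective divisor for some $K$.

Now consider an edge of the path, and write $h_F(\theta)=-v_\theta(F)$ and
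$h_G(\theta)=-v_\theta(G)$. Near an irrational $\theta$, these functions are given by
single exponents $(i,j)$ and $(k,l)$. A direct computation gives
\[
h_Fh_G'-h_Gh_F'=\frac{il-jk}{ab}.
\]
By Lemma~\ref{lem:index}, applied at a point of $S\cap Z$, this is at most
$C\deg P\cdot e_n$ in absolute value. Since $h_G=\varphi_n\ge c$ on the edge, we get
$|(h_F/h_G)'|\le C\deg P\cdot e_n/c^2$ almost everywhere. Integrate, and sum over the
edges of the path.
\end{proof}

\subsection{A maximum principle}

Proposition~\ref{prop:ratio} is useful only along paths on which $\varphi_n$ stays
large. The next proposition provides them.

\begin{prop}\label{prop:max}
For every $n$ and every vertex $v$ of $\Gamma$, there is a path from $v$ to one of
$w_1,\dots,w_s$ on which $\varphi_n\ge\varphi_n(v)$.
\end{prop}

\begin{proof}
Let $E$ be the divisor corresponding to $v$, and let $e$ be the dimension of its image
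in $\overline X$. Put $c=\varphi_n(v)$. If $e=N-1$, then $v$ is one of the $w_i$.
Assume $e\le N-2$. By descending induction on $e$, it is enough to join $v$, inside
$\{\varphi_n\ge c\}$, to a vertex whose divisor has image of dimension greater than $e$.

Let $S$ be cut out by $e$ general hyperplanes of $\P^M$ and $N-2-e$ general members of
$|A|$. It is a smooth irreducible surface, and $H|_S$ is nef and big. It meets $E$,
because $E\cdot H^e\cdot A^{N-1-e}>0$. By \S\ref{subsec:monomial}, we may compute
$\varphi_n$ on the dual graph of $H|_S$. Blowing up a node of $H|_S$ subdivides an edge,
and every rational point of the edge is reached in this way. So we may assume that
$\varphi_n$ is affine on each edge.

Write $H|_S=\sum_Dm_DD$, and let $\psi_D$ be the value of $\varphi_n$ at the vertex $D$.
The functions $1$ and $x_j\circ f^n$ are regular outside $H|_S$. They span a linear
system without fixed components, which contains the divisor
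\[
B=\sum_D\psi_D\,m_DD.
\]
Hence $B$ is nef.

Fix a component of $E\cap S$. Let $\mathcal K$ be the set of vertices which can be
joined to it through vertices with $\psi_D\ge c$. We claim that $H\cdot D>0$ for some
$D\in\mathcal K$. Suppose not. Choose $c'<c$ such that $\psi_D\le c'$ for every vertex
$D\notin\mathcal K$ adjacent to $\mathcal K$, and set
\[
R=\sum_{D\in\mathcal K}(\psi_D-c')\,m_DD.
\]
This divisor is effective and nonzero, and $H\cdot R=0$. So $R^2<0$ by the Hodge index
theorem. The components of $B-c'H-R$ which meet $R$ lie outside $\mathcal K$, and have
nonpositive coefficients. Therefore
\[
0\le B\cdot R=(B-c'H)\cdot R\le R^2<0.
\]
This contradiction proves the claim.

A curve $D\in\mathcal K$ with $H\cdot D>0$ was not created by our blow-ups. So it comes
from a component $E'$ of $H$ on $Y$ with $E'\cdot H^{e+1}\cdot A^{N-2-e}>0$. The image
of $E'$ in $\overline X$ has dimension greater than $e$, as required.
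\end{proof}

\section{A three-term inequality}

For $1\le i\le s$ and $0\le j\le s$, consider the valuation $F\mapsto w_i(F\circ f^j)$.
It is a multiple of a divisorial valuation, because $f$ is generically finite.
Whenever $\varphi_j(w_i)>0$, let
\[
v_{i,j}(F)=\frac{w_i(F\circ f^j)}{\varphi_j(w_i)}.
\]
From now on, we choose $Y$ so that all the $v_{i,j}$ are vertices of $\Gamma$. Notice that
\begin{equation}\label{eq:shift}
\frac{v_{i,j}(P\circ f^m)}{\varphi_m(v_{i,j})}=\frac{w_i(P\circ f^{m+j})}{\varphi_{m+j}(w_i)}
\end{equation}
when the denominators are nonzero. So moving from one of these vertices to another
amounts to shifting the time.

\begin{lem}\label{lem:path}
Suppose $\varphi_{m+s}(w_i)>0$. Then there are integers $0\le j<j'\le s$ and a path from
$v_{i,j}$ to $v_{i,j'}$ on which $\varphi_m\ge d_1^{-s}\varphi_{m+s}(w_i)$.
\end{lem}

\begin{proof}
By \eqref{eq:submult}, the vertices $v_{i,0},\dots,v_{i,s}$ are all defined, and
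\[
\varphi_m(v_{i,j})=\frac{\varphi_{m+j}(w_i)}{\varphi_j(w_i)}
\ge\frac{\varphi_{m+s}(w_i)}{d_{s-j}\,d_j}\ge d_1^{-s}\varphi_{m+s}(w_i).
\]
Proposition~\ref{prop:max} joins each of them to one of $w_1,\dots,w_s$, preserving this
lower bound. Two of these $s+1$ paths end at the same vertex. Their union contains the
required path.
\end{proof}

\begin{thm}\label{thm:three}
There is a constant $C$ such that, for every $n\ge s$, some $L\in\{1,\dots,s\}$ satisfies
\[
d_{n-L}\,d_{n+L}\ge d_n^2-Ce_n.
\]
If $s=1$, in particular if $X=\C^N$, then $|d_{n-1}d_{n+1}-d_n^2|\le Ce_n$.
\end{thm}

\begin{proof}
Choose $i$ with $\varphi_n(w_i)=d_n$, and write $z_l=\varphi_l(w_i)$. Apply
Lemma~\ref{lem:path} with $m=n-s$. Put $L=j'-j$ and $\rho=z_{m+j'}/z_{m+j}$.

Let $Q$ be an affine form with $-w_i(Q\circ f^l)=z_l$ for all $l\le n+s$. For
$0\le k\le s$, the function $P=Q\circ f^k$ has degree at most $d_1^s$.
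Proposition~\ref{prop:ratio} and \eqref{eq:shift} give
\[
\left|\frac{z_{m+j+k}}{z_{m+j}}-\frac{z_{m+j'+k}}{z_{m+j'}}\right|\le C\,\frac{e_m}{d_n^2}.
\]
By \eqref{eq:degk}, we have $e_m\le Ce_n$, and $z_l\le d_l\le Cd_n$ for $m\le l\le n$.
Multiply the last inequality by $z_{m+j'}$, and take $k=s-j'$ and $k=s-j$. We get
\[
|\rho z_{n-L}-z_n|\le Ce_n/d_n,\qquad |\rho z_n-z_{n+L}|\le Ce_n/d_n.
\]
Consequently
\[
|z_{n-L}z_{n+L}-z_n^2|
=\bigl|z_{n-L}(z_{n+L}-\rho z_n)+z_n(\rho z_{n-L}-z_n)\bigr|\le Ce_n.
\]
The first assertion follows, since $z_n=d_n$ and $0\le z_l\le d_l$. If $s=1$, then $L=1$
and $z_l=d_l$ for all $l$.
\end{proof}

\begin{rem}
The inequality fails for projective varieties. Let $E$ be an elliptic curve. The
automorphism $(x,y)\mapsto(x+y,y)$ of $E\times E$ has constant $\deg_2$, while
$\deg_1$ of its $n$-th iterate is a quadratic polynomial in $n$.
\end{rem}

\section{Estimates of the degree sequence}

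\subsection{The remainder in the non-resonant case}

\begin{thm}\label{thm:remainder}
Assume $\lambda_2<\lambda_1^2$. Then there is a periodic sequence $C_n\ge1$ such that
\[
\deg(f^n)=C_n\lambda_1^n+O\bigl(\deg_2(f^n)/\lambda_1^n\bigr).
\]
If $s=1$, in particular if $X=\C^N$, then $C_n$ is constant.
\end{thm}

\begin{proof}
Write $\lambda=\lambda_1$ and $\varepsilon_n=e_n/\lambda^{2n}$. By hypothesis,
$\sum\varepsilon_n$ converges. So \eqref{eq:degk} gives
\begin{equation}\label{eq:tail}
\sum_{k\ge n}\varepsilon_k\le C\varepsilon_n,\qquad \varepsilon_{n-1}\le C\varepsilon_n.
\end{equation}
By Theorem~\ref{thm:cited}(1) we have $d_n\le C\lambda^n$. With \eqref{eq:submult}, this
shows that every valuation $v$ satisfies
\begin{equation}\label{eq:monotone}
\frac{\varphi_{m}(v)}{\lambda^{m}}\le C\,\frac{\varphi_n(v)}{\lambda^n}\qquad\text{for all }m\ge n.
\end{equation}
Hence, for each $i$, the sequence $\varphi_n(w_i)/\lambda^n$ either tends to $0$ or is
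bounded away from $0$. Let $I$ be the set of indices of the second kind. Since
$d_n\ge\lambda^n$, we have $d_n=\max_{i\in I}\varphi_n(w_i)$ for large $n$.

Fix $i\in I$, and write $z_n=\varphi_n(w_i)$. For each $m$, Lemma~\ref{lem:path} gives
integers $j<j'$ and a path from $v_{i,j}$ to $v_{i,j'}$ on which
$\varphi_m\ge c\lambda^m$. Here $c>0$ is independent of $m$. The same integers and the
same path occur for infinitely many $m$. By \eqref{eq:monotone}, after decreasing $c$,
we have $\varphi_m\ge c\lambda^m$ on this path for \emph{all} $m$.

Put $L=j'-j$ and $q_n=z_{n+1}/z_n$, so that $0<q_n\le d_1$. For each $m$, apply
Proposition~\ref{prop:ratio} to $P=Q\circ f$, with $Q$ a general affine form. By
\eqref{eq:shift} we get $|q_{m+j}-q_{m+j'}|\le C\varepsilon_m$. That is,
\[
q_{n+L}-q_n=O(\varepsilon_n).
\]
Let $\rho_n=z_{n+L}/z_n=q_n\cdots q_{n+L-1}$. Then
$\rho_{n+1}-\rho_n=O(\varepsilon_n)$. By \eqref{eq:tail}, the sequence $\rho_n$
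converges with error $O(\varepsilon_n)$. Its limit is $\lambda^L$, because
$y_n=z_n/\lambda^n$ is bounded away from $0$ and $\infty$. Therefore
\[
y_{n+L}-y_n=y_n(\rho_n\lambda^{-L}-1)=O(\varepsilon_n).
\]
Using \eqref{eq:tail} again, we find an $L$-periodic sequence $c_{i,n}$ with
$y_n=c_{i,n}+O(\varepsilon_n)$.

The theorem follows with $C_n=\max_{i\in I}c_{i,n}$. We have $C_n\ge1$ since
$d_n\ge\lambda^n$. If $s=1$, then $L=1$.
\end{proof}

Example~\ref{ex:period} shows that $C_n$ need not be constant when $s>1$.

The bound $O(\eta^n)$ in \eqref{eq:known} never tends to zero. Our remainder does as
soon as $\lambda_2<\lambda_1$, and this has an arithmetic consequence. Recall that a
\emph{Pisot number} is a real algebraic integer greater than $1$ whose other conjugates,
if any, have modulus less than $1$.

\begin{cor}\label{cor:pisot}
Let $f$ be a dominant polynomial map of $\C^N$ with $\lambda_2<\lambda_1$. Then
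$\lambda_1$ is a Pisot number. For large $n$, the degree $\deg(f^{n+1})$ is the integer
nearest to $\lambda_1\deg(f^n)$.
\end{cor}

\begin{proof}
We have $\lambda_1>\lambda_2\ge1$, so Theorem~\ref{thm:remainder} applies. It shows that
$d_n-C_0\lambda_1^n$ tends to $0$ exponentially fast. This gives the second assertion.
Pisot's theorem \cite[Chapter I]{Sa} says that a real number $\lambda>1$ is a Pisot number
if, for some real $C_0\ne0$, the distances from $C_0\lambda^n$ to $\Z$ are square
summable. This gives the first.
\end{proof}

For example, an automorphism of $\C^3$ has $\lambda_2(f)=\lambda_1(f^{-1})$. So if
$\lambda_1(f)$ and $\lambda_1(f^{-1})$ are different, the larger one is a Pisot number.

\subsection{The polynomial factor in the resonant case}\label{subsec:res}

Recall that $r$ is the largest integer with $\lambda_r=\lambda_1^r$. By log-concavity,
$\lambda_k=\lambda_1^k$ for all $k\le r$.

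\begin{thm}\label{thm:resonant}
Assume $r\ge2$. Then
\[
\deg(f^n)=O\bigl(n^{2(r-1)^2/r}\,\lambda_1^n\bigr).
\]
In particular $\ell_f\le1$ if $r=2$, and $\ell_f<N$ if $N\le3$.
\end{thm}

\begin{proof}
We run the discrete maximum principle of \cite{Hu}, with Theorem~\ref{thm:three} in
place of Hu's inequality in codimension one. Set
\[
a_0(n)=1,\qquad a_1(n)=\frac{d_n}{\lambda_1^n},\qquad
a_k(n)=\frac{\deg_k(f^n)}{\lambda_1^{kn}}\quad(2\le k\le r).
\]
Then $\log a_k(n)=o(n)$. The sequence $a_r$ is bounded: it is constant if $r=N$, and
Theorem~\ref{thm:cited}(1) applies otherwise. Set $b_0=0$ and
\[
b_k=2k(r-k)-\frac{2(r-k)}{r}\qquad(1\le k\le r).
\]
Then $b_r=0$ and $b_1=2(r-1)^2/r$. For $1\le k\le r-1$ we have $b_k\ge1$, and
\[
2b_k-b_{k-1}-b_{k+1}=\gamma_k,\qquad\text{where $\gamma_1=2$ and $\gamma_k=4$ for $k\ge2$.}
\]

For $K>0$ and $\delta>0$, consider the function
\[
U(k,n)=\log a_k(n)-b_k\log n-Kk(r-k)-\delta n,\qquad 0\le k\le r,\ n\ge1.
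\]
It attains its maximum at some point $(k,n)$. Suppose that $1\le k\le r-1$ and $n>s$.
Comparing with the points $(k\pm1,n)$ gives
\begin{equation}\label{eq:space}
\frac{a_{k-1}(n)\,a_{k+1}(n)}{a_k(n)^2}\le e^{-2K}n^{-\gamma_k}.
\end{equation}
Comparing with the points $(k,n\pm L)$, for $1\le L\le s$, gives
\begin{equation}\label{eq:time}
\frac{a_k(n-L)\,a_k(n+L)}{a_k(n)^2}\le\Bigl(1-\frac{L^2}{n^2}\Bigr)^{b_k}\le1-\frac1{n^2}.
\end{equation}

If $k=1$, then Theorem~\ref{thm:three} and \eqref{eq:space} show that the left side of
\eqref{eq:time} is at least $1-Ce^{-2K}n^{-2}$ for some $L$. If $k\ge2$, then
Theorem~\ref{thm:cited}(2) and \eqref{eq:space} show that it is at least
$1-Ce^{-K}n^{-2}$ for $L=1$. The constants do not depend on $K$ or $\delta$. Fix $K$ so
large that both cases contradict \eqref{eq:time}.

The maximum is therefore attained at a point with $k\in\{0,r\}$ or $n\le s$. At such
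points $U$ is bounded above independently of $\delta$. Letting $\delta\to0$, we conclude
that $a_1(n)=O(n^{b_1})$. Finally, $b_1=1$ for $r=2$, and $b_1=8/3$ for $r=3$.
\end{proof}

\section{Monomial maps and sharpness}

A monomial map is given by an integer matrix. Its dynamical degree $\lambda_k$ is the
product of the $k$ largest moduli of the eigenvalues \cite{FW,L2}. These maps show that
our estimates are sharp.

\begin{ex}
For $a\ge1$, the map $f(x,y)=(x^ay,y^a)$ has $r=2$ and $\deg(f^n)=a^n+na^{n-1}$; see
\cite{L1}. So Theorem~\ref{thm:resonant} is optimal for $r=2$.
\end{ex}

For Theorem~\ref{thm:remainder}, we use a pair of subdominant eigenvalues with
irrational argument. The effect of such eigenvalues on degree sequences was found by
Hasselblatt and Propp \cite{HP}, and studied further in \cite{BK,BDJ,Ng}.

\begin{thm}\label{thm:sharp}
For $N\ge3$, the polynomial map
\[
f(x_1,\dots,x_N)=(x_1x_2,\ x_3^4,\ x_1,\ x_4,\dots,x_N)
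\]
has $\lambda_1=2$ and $\lambda_2=2\sqrt2$. The series $\sum_n\deg(f^n)t^n$ extends
meromorphically to the disc $|t|<\lambda_1/\lambda_2$, and the boundary of this disc is a
natural boundary. In particular, the remainder in Theorem~\ref{thm:remainder} is not
$O(\eta^n)$ for any $\eta<\lambda_2/\lambda_1$.
\end{thm}

\begin{proof}
Let $\alpha_n,\beta_n,\gamma_n$ be the degrees of the first three components of $f^n$.
They equal $1$ for $n=0$, and
\[
\alpha_{n+1}=\alpha_n+\beta_n,\qquad\beta_{n+1}=4\gamma_n,\qquad\gamma_{n+1}=\alpha_n.
\]
The characteristic polynomial of this system is $T^3-T^2-4=(T-2)(T^2+T+2)$. Its roots are
$2$, $\zeta$ and $\bar\zeta$, where
\[
\zeta=\frac{-1+\sqrt{-7}}{2}=\sqrt2\,e^{i\theta}.
\]
This gives $\lambda_1$ and $\lambda_2$. The number $e^{2i\theta}=(-3-\sqrt{-7})/4$ is not an
algebraic integer, so $\theta/\pi$ is irrational.

The sequence $u_n=\alpha_n-\beta_n$ begins with $0,-2,2$. It satisfies the cubic
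recurrence, and $u_2+u_1+2u_0=0$. Hence $u_{n+2}+u_{n+1}+2u_n=0$ for all $n$, and
$u_n=-\frac4{\sqrt7}\,2^{n/2}\sin n\theta$. Since $1\le\gamma_n\le\alpha_n$, we get
\[
\deg(f^n)=\max\{\alpha_n,\beta_n\}
=\frac{\alpha_n+\beta_n}2+\frac2{\sqrt7}\,2^{n/2}\,|\sin n\theta|.
\]
The first summand has a rational generating function. For the second we use the Fourier
series $|\sin x|=\frac2\pi\sum_{k\in\Z}e^{2ikx}/(1-4k^2)$. Up to a nonzero constant
factor, its generating function is
\[
G(t)=\sum_{k\in\Z}\frac1{1-4k^2}\cdot\frac1{1-\sqrt2\,e^{2ik\theta}\,t},
\]
which is holomorphic for $|t|<1/\sqrt2$. The points $t_k=e^{-2ik\theta}/\sqrt2$ are
distinct. By dominated convergence, $(1-\rho)G(\rho t_k)$ tends to $1/(1-4k^2)\ne0$ as
$\rho\to1^-$. So $G$ is unbounded near every $t_k$. These points are dense in the circle
$|t|=1/\sqrt2$, and so $G$ has no meromorphic continuation across any arc of it.

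A remainder $O(\eta^n)$ would give a meromorphic continuation to $|t|<1/\eta$. This proves
the last assertion.
\end{proof}

\end{document}
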